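\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathfrak P}\newcommand{\FF}{\mathfrak F}
\newcommand{\ft}{\mathfrak t}\newcommand{\g}{\mathfrak g}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
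\newcommand{\cM}{\mathcal M}\newcommand{\var}{\mathcal V}
\newcommand{\tA}{\widetilde A}\newcommand{\tX}{\widetilde X}
\newcommand{\la}{\lambda}\newcommand{\La}{\Lambda}

\begin{document}
\title{Primitive ideals in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two theorems on the way the primitive ideals of a quantized conical
symplectic singularity depend on the quantization parameter. We assume neither
a symplectic resolution, nor a torus action, nor regularity of the parameter.
The first theorem extends Joseph's \emph{Goldie rank polynomials} to this
setting. The second is a partial converse to Ginzburg's \emph{Irreducibility
theorem}: every symplectic leaf over which a new curve class is contracted is
the associated variety of a primitive ideal in some quantization. It follows
that a singularity all of whose quantizations are simple is $\Q$-factorial and
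terminal, and that the universal quantization of any other isolated singularity
is residually finite dimensional. An example shows that the converse theorem
needs a hypothesis beyond the obvious dimension count.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
\subsection{}
Ginzburg \cite{Gi} showed that two basic theorems on primitive ideals in the
enveloping algebra $U\g$ of a semisimple Lie algebra hold for much more general
filtered algebras. They are the irreducibility of associated varieties and the
theorem of Duflo. Both concern one central character at a time.

Much of the classical theory comes from letting the central character move.
Primitive ideals then form coherent families \cite{BJ}, and the Goldie rank along
a family is a polynomial \cite{Jo}. One also knows which nilpotent orbits are
associated varieties, and that finite dimensional representations separate the
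elements of $U\g$.

We ask how much of this survives for the quantizations $A_\la$ of an arbitrary
conical symplectic singularity $X$. This class contains the central reductions of
$U\g$ and of finite $W$-algebras, and the spherical symplectic reflection
algebras. By \cite{XZ,Od}, every symplectic singularity is formally conical.
We prove that coherent families and Goldie rank polynomials exist in all cases.
We also give a geometric condition on a symplectic leaf which guarantees that it
is an associated variety.

In general $A_\la$ has no highest weight modules. However, the whole family
$\{A_\la\}$ is the weight zero part of a single algebra $\tA$ with an inner
torus action. This algebra quantizes the Cox ring of the universal Poisson
deformation of $X$. Coherent families are weight modules over $\tA$, and we produce
primitive ideals of $A_\la$ by applying a Jacquet functor to $\tA$.

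\subsection{}
For torus reductions of Weyl algebras, the results below go back to Musson and
Van den Bergh \cite{MV}, and our use of weight modules follows theirs. Translation
bimodules for symplectic resolutions were introduced by Braden, Proudfoot and
Webster \cite{BPW}, after Gordon and Stafford \cite{GS}. Where their localization
theorem applies, the polynomiality of dimensions is a consequence of
Riemann--Roch. For quiver varieties, much finer results on finite dimensional
representations are due to Bezrukavnikov and Losev \cite{BL}. The point of the
present paper is that $X$ and $\la$ are arbitrary.

The symplectic form in \S3 is a version of Kaledin's twistor deformation
\cite{Ka2}. The bimodule of \S5 plays the role of the Jacquet bimodule of
\cite{Gi}. We construct it by specialization, as in \cite{ENV}, and a count of
multiplicities takes the place of Gabber's separation theorem.

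Two questions remain unanswered here. Losev, Mason-Brown and Matvieievskyi
\cite{LMM} conjecture that the canonical quantization of $X$ is simple. This
would imply that $X$ is $\Q$-factorial and terminal if and only if all its
quantizations are simple. We prove the ``if'' part only. Also, our condition on a
leaf is sufficient but not necessary, so the following is still open.

\begin{problem}
Describe all the leaves of $X$ that are associated varieties of primitive ideals
in some $A_\la$.
\end{problem}

\section{Main results}
\subsection{}\label{setup}
We work over $\C$. Let $X$ be a \emph{conical symplectic singularity} of positive
dimension. Thus $X$ is normal and affine, $\C[X]$ is nonnegatively graded with
$\C[X]_0=\C$, and $X^{\rm reg}$ has a symplectic form of weight $d>0$ that extends
regularly to a resolution. Such a variety has finitely many symplectic leaves
\cite{Ka1}. A \emph{quantization} of $X$ is a filtered algebra whose commutator
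lowers degrees by $d$ and whose associated graded Poisson algebra is $\C[X]$.

For an ideal $I$ we write $\var(I)$ for the zero set of $\gr I$. If $I$ is prime,
the quotient by $I$ is an order in a matrix algebra ${\rm Mat}_r(D)$ over a skew
field. We call $\rk I=r$ the \emph{Goldie rank} and $D$ the \emph{Goldie field}.
The unit ideal has rank $0$. The annihilator of a simple module of finite
dimension $r$ has rank $r$. We use two general results.

\begin{itemize}
\item[(I)] In a quantization of $X$, the variety of a primitive ideal is the
closure of one leaf \cite{Gi}.
\item[(II)] Let $A$ be a nonnegatively filtered algebra such that $\gr A$ is a
finitely generated commutative Poisson algebra with finitely many leaves. Then
$A$ has finitely many prime ideals, and all of them are primitive
\cite[Appendix by I.~Losev]{ES}.
\end{itemize}

Fix a $\Q$-factorial terminalization $\pi:Y\to X$, and put
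$\PP=H^2(Y^{\rm reg},\C)$. There is a filtered $\C[\PP]$-algebra $A_\PP$, the
\emph{universal quantization}, whose fibers $A_\la$, $\la\in\PP$, exhaust the
quantizations of $X$ \cite{Lo}. Fix a free subgroup $\La\subset\Pic Y$ of finite
index. The first Chern class identifies $\La\otimes\C$ with $\PP$. Let
$\La^+\subset\La$ be the set of nef classes. Let $T$ be the torus with character
lattice $\La$, so that $\ft^*=\PP$ and $\ft\subset A_\PP$.

\begin{proposition}\label{cox}
There is a conical symplectic singularity $\tX$ with a Hamiltonian $T$-action,
and a quantization $\tA=\bigoplus_{\chi\in\La}\tA_\chi$ of $\tX$, such that
$\tA_0=A_\PP$ and $[\xi,a]=\chi(\xi)a$ for all $\xi\in\ft$, $a\in\tA_\chi$.
\end{proposition}

\subsection{}
We regard ideals of $A_\la$ as ideals of $\tA_0$. For an ideal $I$ of $A_\la$ and
$\chi\in\La$, put
\[
I_\chi=\{a\in\tA_0\mid \tA_{-\chi}\,a\,\tA_\chi\subset I\}.
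\]
This is an ideal of $A_{\la+\chi}$. Our first result is proved in \S4.

\begin{theorem}[Goldie rank polynomials]\label{goldie}
Let $I$ be a primitive ideal of $A_\la$.

{\sf(i)} Each $I_\chi$ is either primitive or the unit ideal. If it is primitive,
it has the same associated variety and the same Goldie field as $I$, and
$(I_\chi)_\psi=I_{\chi+\psi}$ for all $\psi\in\La$.

{\sf(ii)} There are $\chi_0\in\La$ and a polynomial $p_I$ on $\La$ such that
\[
\rk I_\chi=p_I(\chi)\qquad\text{for all }\chi\in\chi_0+\La^+.
\]

{\sf(iii)} Suppose that $p_I$ is nonzero, of degree $k$. Its leading form is a
positive linear combination of intersection numbers $\chi\mapsto(\chi^k\cdot Z)$,
where the $Z$ are $k$-dimensional subvarieties of the fiber of $\pi$ over a
general point of $\var(I)$. If $Y$ is smooth, then
$2k=\dim X-\dim\var(I)$.
\end{theorem}

When $X$ is the nilpotent cone of $\g$, the variety $Y$ is the Springer resolution
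and $\La$ may be taken to be the weight lattice. The theorem then gives Joseph's
polynomials and their degrees, for weights deep in the dominant chamber.

\subsection{}
For $x\in X$ let $\PP_x\subset\PP$ be the subspace of classes that have degree zero
on every curve in $\pi^{-1}(x)$. We will see that it depends only on the leaf $S$
through $x$, so we also denote it by $\PP_S$. We will also see that
$\PP_S\subset\PP_{S'}$ whenever $S\subset\overline{S'}$.

\begin{definition}
A leaf $S$ is \emph{essential} if $\PP_S\ne\PP_{S'}$ for every leaf $S'\neq S$
whose closure contains $S$.
\end{definition}

The remaining results are proved in \S5.

\begin{theorem}[Existence theorem]\label{exist}
Let $S$ be an essential leaf. There is $\la_0\in\PP$ such that, for every
$\la\in\la_0+\PP_S$, the algebra $A_\la$ has a primitive ideal with associated
variety $\overline S$.
\end{theorem}

\begin{corollary}\label{simple}
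If all quantizations of $X$ are simple, then $X$ is $\Q$-factorial and terminal.
\end{corollary}

At the vertex of $X$ one can say more.

\begin{theorem}\label{rfd}
Assume that $\PP_x\ne0$ for every point $x$ other than the vertex. Then the finite
dimensional simple modules separate the elements of $A_\PP$. In particular,
$A_\la$ has a nonzero finite dimensional module for a Zariski dense set of $\la$.
\end{theorem}

The assumption holds for every isolated singularity that is not $\Q$-factorial and
terminal. For the nilpotent cone of $\mathfrak{sl}_2$ one recovers the classical
separation theorem. In a nilpotent cone of large rank most leaves are inessential,
although they are all associated varieties.

\section{The quantized Cox ring}
\subsection{}
We recall the deformation theory of $Y$. See \cite{Na2,Na3}, \cite[\S\S2--3]{Lo}
and \cite[\S4]{LMM}.

\begin{itemize}
\item[(a)] The action of $\C^*$ lifts to $Y$. The variety $Y$ has canonical
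singularities and trivial canonical class, and it is smooth in codimension three.
\item[(b)] There is a flat $\C^*$-equivariant Poisson family $\cY\to\PP$ with
special fiber $Y$, where the linear functions on $\PP$ have weight $d$. It is
projective over $\cX=\Spec\C[\cY]$, and $\cX$ is a flat deformation of $X$ with
contracting $\C^*$-action. The map $\cY\to\cX$ is birational on every fiber and is
an isomorphism on a general fiber. Each $\chi\in\La$ extends to a
$\C^*$-equivariant line bundle $\cL_\chi$ on $\cY$.
\item[(c)] Let $\cY^\circ$ be the smooth locus of $\cY\to\PP$. Then
$H^1(\cY^\circ,\cO)=0$. The class of the relative symplectic form $\omega$ in
relative de Rham cohomology is the tautological one: over $\la$ it equals $\la$.
\item[(d)] The algebra $A_\PP$ consists of the global sections of a canonical
filtered quantization of $\cY^\circ$ over $\C[\PP]$. Any other such quantization
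is obtained from the canonical one by a translation of $\PP$.
\end{itemize}

Choose the $\cL_\chi$ multiplicatively, starting from a basis of $\La$. They
define a $T$-torsor $P\to\cY$. Put
\[
R=\C[P]=\bigoplus_{\chi\in\La}R_\chi,\qquad R_\chi=\Gamma(\cY,\cL_\chi),\qquad
\tX=\Spec R .
\]
Then $R_0=\C[\cX]$. We write $\mu$ for the projection $\tX\to\cX\to\PP=\ft^*$.

\subsection{Proof of Proposition \ref{cox}}
By (b), the map $\cY\to\cX$ contracts no divisor. So $R$ is a Veronese subring of
the Cox ring of $\cX$. The cone $\cX$ has Gorenstein canonical singularities,
being a deformation of $X$. The Cox ring of a log terminal cone is finitely
generated and has rational singularities \cite{Br}. By Boutot's theorem the same
holds for $R$. Since $\La$ contains a relatively ample class, $P$ is open in
$\tX$. Since $\C[P]=\C[\tX]$, its complement has codimension at least two.

\emph{The symplectic form.} Let $P^\circ$ be the restriction of $P$ to
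$\cY^\circ$. Choose trivializations $t_i:P|_{U_i}\to T$ over an affine cover of
$\cY^\circ$, with transition functions $g_{ij}=t_i/t_j$. By (c), the form $\omega$
is cohomologous, up to a sign fixed by conventions, to the \v Cech cocycle
$\langle\mu,d\log g_{ij}\rangle$. Since $H^1(\cY^\circ,\cO)=0$, this gives
relative $1$-forms $\alpha_i$ with
\[
d\alpha_i=\omega,\qquad \alpha_j-\alpha_i=\pm\langle\mu,d\log g_{ij}\rangle .
\]
The forms $\alpha_i\pm\langle\mu,d\log t_i\rangle$ glue to a $T$-invariant $1$-form
on $P^\circ$, relative to $\PP$. The obstruction to lifting it to an invariant
absolute form lies in $H^1(\cY^\circ,\cO)\otimes\PP^*=0$. Take the component
$\alpha$ of weight $d$ of a lift, and put $\Omega=d\alpha$.

The form $\Omega$ restricts on each fiber of $\mu$ to the pullback of $\omega$,
and $\iota_\xi\Omega=\mp\,d\langle\mu,\xi\rangle$ for $\xi\in\ft$. A vector in the
kernel of $\Omega$ is therefore tangent to a fiber of $\mu$, hence tangent to a
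$T$-orbit, hence zero. So $\Omega$ is symplectic, and it induces the given Poisson
structure on $\cX$. We fix the sign in the identification $\PP=\ft^*$ so that
$\mu$ is the moment map.

The form $\Omega$ extends to a symplectic form on $\tX^{\rm reg}$. Its top power
trivializes the canonical class, so $\tX$ has rational Gorenstein singularities.
By \cite{Na1}, $\tX$ has symplectic singularities.

\emph{The grading.} Consider the action of $\C^*\times T$ on $R$. If a product of
nonzero homogeneous elements has weight zero, it is a nonzero constant. Each
factor is then a nowhere vanishing section of some $\cL_\chi$. This forces
$\chi=0$, and the factor is a constant. Hence the weights of a set of nonconstant
homogeneous generators of $R$ lie in an open half space. Choose a cocharacter
$(a,\sigma)$ that is positive on all of them. Then $a>0$, and $\Omega$ has weight
$ad$. This makes $\tX$ conical. On $R_0$ the new grading is the old one multiplied
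by $a$.

\emph{The quantization.} Let $\tA$ be any quantization of $\tX$, which exists by
\cite{Lo}. Its filtered automorphisms form a linear algebraic group, which maps
to the automorphism group of $R$ with unipotent kernel. The Lie algebra of the
image contains $\ft$, because the components of $\mu$ lift to $\tA$. Hence the
action of $T$ lifts to $\tA$.

All Poisson derivations of $R$ are Hamiltonian \cite[\S2]{Lo}. By induction on
the degree, each $\xi\in\ft$ acts on $\tA$ by the commutator with a lift of
$\langle\mu,\xi\rangle$. Averaging over $T$, we choose these lifts in $\tA_0$. They
are then central in $\tA_0$.

Finally, microlocalize $\tA$ to $P^\circ$ and take $T$-invariants. The result is a
filtered quantization of $\cY^\circ$ over $\C[\PP]$. Its algebra of global
sections is $\tA_0$, as one sees on associated graded algebras. By (d) we may add
constants to the lifts so that $\tA_0=A_\PP$. \qed

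\subsection{}\label{stab}
We have $\cX=\tX/\!/T$. Let $x\in X$, and let $T_x$ be the stabilizer of the
closed orbit over $x$. A character $\chi$ is trivial on $T_x$ if and only if some
element of $R_\chi R_{-\chi}$ does not vanish at $x$. This holds if and only if
$\cL_\chi$ is trivial over a neighborhood of $x$ in $\cX$. Since $\cY$ and $\cX$
have rational singularities, some power of $\cL_\chi$ has this property exactly
when $\chi$ has degree zero on all curves in $\pi^{-1}(x)$
\cite[12.1.4]{KM}. Thus
\begin{equation}\label{perp}
\PP_x=({\rm Lie}\,T_x)^\perp .
\end{equation}
For a rational subspace $\FF\subset\PP$, the set
$X_\FF=\{x\in X\mid\PP_x\subset\FF\}$ is therefore cut out by the Poisson ideal
$\sum_{\chi\notin\FF}R_\chi R_{-\chi}$. It is a closed union of leaves. This proves
the two assertions made in \S2.3. It also shows that if $S$ is essential and
$\FF=\PP_S$, then $\overline S$ is an irreducible component of $X_\FF$.

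\section{Proof of Theorem \ref{goldie}}
\subsection{}
Let $M$ be a simple $A_\la$-module with annihilator $I$. Let $\widetilde M$ be the
quotient of $\tA\otimes_{\tA_0}M$ by the largest graded submodule that meets $M$
trivially. It has no proper nonzero graded submodules. Hence each component
$\widetilde M_\chi$ is zero or simple over $\tA_0$.

A vector $v\in\widetilde M_\chi$ vanishes if and only if $\tA_{-\chi}v=0$. So the
annihilator of $\widetilde M_\chi$ is $I_\chi$. If $\widetilde M_\chi\neq0$, the
same construction applied to it returns $\widetilde M$ with shifted grading. This
gives the first and the last assertions of (i).

\subsection{}
Put $Q=\tA_0/I$ and $Q_\chi=\tA_0/I_\chi$, and let $K={\rm Mat}_r(D)$ be the ring
of fractions of $Q$. Define
\[
L=\bigoplus_\chi L_\chi,\qquad
L_\chi=\tA_\chi\big/\{b\in\tA_\chi\mid \tA_{-\chi}b\subset I\}.
\]
This is a cyclic left $\tA$-module and a right $Q$-module. Each $L_\chi$ is
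finitely generated over $\tA_0$ on either side, and its left annihilator is
$I_\chi$. It is torsion free over $Q$ by its definition.

\begin{lemma}\label{context}
If $I_\chi$ is proper, the ring of fractions $K_\chi$ of $Q_\chi$ is
$\End_K(L_\chi\otimes_QK)$.
\end{lemma}

\begin{proof}
Put $V=L_\chi\otimes_QK$. Suppose that a regular element of $Q_\chi$ kills the
class of $b\in\tA_\chi$. Then $b\tA_{-\chi}\subset I_\chi$, that is,
$(\tA_{-\chi}b)(\tA_{-\chi}\tA_\chi)\subset I$. The ideal $\tA_{-\chi}\tA_\chi$ is
not contained in the prime ideal $I$, so the class of $b$ is zero. Regular
elements of $Q_\chi$ thus act injectively on $V$, hence bijectively. We get an
embedding $K_\chi\subset\End_KV$.

The left $K_\chi$-module $K_\chi L_\chi\subset V$ has finite length. Regular
elements of $Q$ act on it injectively from the right, hence bijectively. So
$K_\chi L_\chi=V$.

Each $b'\in\tA_{-\chi}$ defines a $K$-linear map $V\to K$. These maps have no
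common kernel, so they generate $\Hom_K(V,K)$ over $K$. For $b\in\tA_\chi$, the
element $bb'$ acts on $V$ by $v\mapsto b\cdot b'(v)$. Multiplying on the left by
$K_\chi$, we see that $K_\chi$ contains all maps $v\mapsto u\cdot b'(v)$ with
$u\in V$. These span $V\otimes_K\Hom_K(V,K)=\End_KV$.
\end{proof}

So $I_\chi$ has Goldie field $D$, and its rank is the length of the $K$-module
$L_\chi\otimes_QK$.

By (I), the variety $\var(I)$ is irreducible. Let $\eta$ be its generic point. For
a finitely generated right $Q$-module $E$, let $e(E)$ be the length of $\gr E$ at
$\eta$, computed with any good filtration. This function is additive. It vanishes
on $Q/cQ$ for regular $c$, and hence on all torsion modules. It is therefore
proportional to the length of $E\otimes_QK$. Consequently
\begin{equation}\label{rank}
\rk I_\chi=\frac{r}{e(Q)}\;e(L_\chi)\qquad\text{for all }\chi\in\La .
\end{equation}

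Give $L$ the quotient filtration from $\tA$, and put $N=\gr L$. This is a cyclic
graded $R$-module killed by $\gr I$. The filtration on $L_\chi$ is good for both
the left and the right action of $\tA_0$. If $I_\chi$ is proper, \eqref{rank} gives
$\Supp N_\chi=\var(I)$. As a left module, $L_\chi$ is a quotient of a finite sum of
copies of $Q_\chi$. Also $Q_\chi$ embeds in a finite sum of copies of $L_\chi$, by
its action on a set of right generators. Hence $\var(I_\chi)=\Supp N_\chi$, and
(i) is proved.

\subsection{}
The restriction of $N$ to $P$ descends to a coherent sheaf $\cF$ on $\cY$. It is
supported on $\pi^{-1}(\var(I))\subset Y$.

For nef $\chi$ one has $H^{>0}(Y,\cL_\chi)=0$, by the Kawamata--Viehweg theorem.
The graded Nakayama lemma then gives $H^{>0}(\cY,\cL_\chi)=0$. Resolve $N$ by
finitely generated free graded $R$-modules. Choose $\chi_0$ such that
$\chi_0-\psi$ is nef for every degree $\psi$ of a generator in the first
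$\dim\cY+2$ terms. The associated resolution of $\cF$ by sums of line bundles shows
that
\[
R\Gamma(\cY,\cF\otimes\cL_\chi)=N_\chi\qquad\text{for }\chi\in\chi_0+\La^+ .
\]

Now localize at $\eta$. The sheaf $\cF_\eta$ has projective support over an
Artinian local ring, and $e(L_\chi)$ is the Euler characteristic of
$\cF_\eta\otimes\cL_\chi$. By Snapper's theorem this is a polynomial in $\chi$. If
$\cF_\eta\ne0$, its degree is $k=\dim\Supp\cF_\eta$. Its leading form is then
$\sum m_Z\,(\chi^k\cdot Z)/k!$, where $\sum m_Z[Z]$ is the $k$-dimensional support
cycle of $\cF_\eta$. Together with \eqref{rank}, this proves (ii) and the first
statement of (iii).

Suppose that $Y$ is smooth. Let $Z$ now be a component of $\Supp\cF$ that dominates
$\var(I)$ with $k$-dimensional general fibers. By Gabber's theorem \cite{Ga},
$\Supp N$ is coisotropic in $P$. So $Z$ is coisotropic in $Y$.

The left ideal defining $L$ is stable under right multiplication by $\tA_0$. Hence
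the Hamiltonian vector fields of functions on $X$ are tangent to $Z$. At a general
point $z\in Z$, the space $(T_zZ)^\perp\subset T_zZ$ is orthogonal to these fields.
It is therefore tangent to the fiber of $Z\to\var(I)$. This gives
\[
k\ \ge\ \dim Y-\dim Z\ =\ \dim X-\dim\var(I)-k .
\]
The opposite inequality is the semismallness of $\pi$ \cite{Ka1}. \qed

\section{The Jacquet bimodule and proof of Theorem \ref{exist}}
\subsection{}
We begin with a standard lemma. Let $E$ be a nonnegatively filtered algebra with
$\gr E$ commutative and finitely generated. Let $W\subset\Spec\gr E$ be closed,
and let $W_0$ be an irreducible component of $W$. For a finitely generated
$\gr E$-module supported on $W$, write $m(-)$ for its length at the generic point
of $W_0$.

\begin{lemma}\label{euler}
Let $C$ be a bounded filtered complex of $E$-modules with good filtrations.
Suppose that the homology of $\gr C$ is supported on $W$. Then so is each
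$\gr H_j(C)$, and
\[
\sum(-1)^j\,m(\gr H_j(C))=\sum(-1)^j\,m(H_j(\gr C)).
\]
\end{lemma}

\begin{proof}
Let $H_j$ be the homology of the Rees complex, let $\hbar$ be the Rees parameter,
and let $T_j\subset H_j$ be the $\hbar$-torsion. There are exact sequences
\begin{gather*}
0\to H_j/\hbar H_j\to H_j(\gr C)\to\ker(\hbar|T_{j-1})\to0,\\
0\to T_j/\hbar T_j\to H_j/\hbar H_j\to\gr H_j(C)\to0 .
\end{gather*}
The filtration of $T_j$ by the $\hbar^iT_j$ is finite, and its quotients are
supported on $W$. So the kernel and the cokernel of $\hbar$ on $T_j$ have the same
multiplicity. The lemma follows.
\end{proof}

\subsection{}
Fix a cocharacter $\gamma:\C^*\to T$. Write $\tA^m$ and $R^m$ for its weight
spaces. Let $W\subset\tX\times\tX$ be defined by the equations
\[
a(x)=0\ \ (a\in R^{<0}),\qquad a(y)=0\ \ (a\in R^{>0}),\qquad
a(x)=a(y)\ \ (a\in R^0).
\]
Thus $(x,y)\in W$ if and only if $\lim_{t\to0}\gamma(t)x$ and
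$\lim_{t\to\infty}\gamma(t)y$ exist and coincide.

\begin{lemma}\label{isotropic}
For any leaves $S_1,S_2$ of $\tX$ one has
$\dim W\cap(S_1\times S_2)\le\frac12(\dim S_1+\dim S_2)$.
\end{lemma}

\begin{proof}
By \cite{Ke}, the reflexive form $\Omega$ can be pulled back, functorially, along
any morphism from a smooth variety to $\tX$.

We first check that its pullback $\Omega_S$ to a leaf $S$ is the symplectic form of
$S$. Take a resolution of $\tX$ to which all vector fields lift. Let $Z$ be the
smooth locus of a component of the preimage of $S$ that dominates $S$. The lift of
a Hamiltonian field $H_g$ is tangent to $Z$. Restricting the identity
$\iota_{H_g}\Omega=dg$ to $Z$, we get $\iota_{H_g}\Omega_S=dg|_S$, as required.

Let $U$ be a smooth locally closed subvariety of $W\cap(S_1\times S_2)$, with
projections $p_1,p_2$. Let $z:U\to\tX$ be the common limit. The map
$(t,u)\mapsto\gamma(t)p_1(u)$ extends to $\mathbb A^1\times U$. The pullback of
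$\Omega$ to $\{t\}\times U$ is independent of $t\ne0$, because $\Omega$ is
$T$-invariant. It therefore has the same value at $t=0$, so
$p_1^*\Omega=z^*\Omega$. In the same way $p_2^*\Omega=z^*\Omega$. Hence $U$ is
isotropic for the symplectic form $\Omega_{S_1}-\Omega_{S_2}$.
\end{proof}

Put
\[
B=\tA^0\Big/\sum_{m>0}\tA^m\tA^{-m},\qquad \Delta=\tA/\tA\,\tA^{<0}.
\]
We identify the fixed locus $\tX^\gamma$ with the closed subset of $\Spec R^0$
defined by $\sum_{m>0}R^mR^{-m}$. Clearly $\Supp\gr B\subset\tX^\gamma$. The next
proposition says that no part of the fixed locus is lost in quantization.

\begin{proposition}\label{jacquet}
One has $\Supp\gr B=\tX^\gamma$, and the $\tA$-module $\Delta$ is faithful.
\end{proposition}

\begin{proof}
Let $E=\tA\otimes\tA^{\rm op}\otimes\C[t]$, with $t$ in filtration degree zero.
Make $E$ act on $\tA[t^{\pm1}]$ by
\[
(a\otimes b)\cdot v=t^{m'-m}\,avb,\qquad a\in\tA^m,\ b\in\tA^{m'} .
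\]
Let $\cM=E\cdot1$, with the quotient filtration, and put $J=\cM/t\cM$. For
$a\in\tA^m$, the generator of $\cM$ is killed by
\begin{equation}\label{rel}
1\otimes a-t^{2m}\,a\otimes1\quad\text{if }m\ge0,\qquad\qquad
a\otimes1-t^{-2m}\,1\otimes a\quad\text{if }m\le0 .
\end{equation}
So the part of $\Supp\gr\cM$ over $t=0$ lies in $W$. After inverting $t$, the
module $\gr\cM$ becomes the coordinate ring of the graph
\[
\Gamma=\{(x,\gamma(t^2)x,t)\mid x\in\tX,\ t\ne0\}.
\]

Let $z\in\tX^\gamma$. Then $(z,z,0)\in\overline\Gamma$. Let $W_0$ be a component of
$\overline\Gamma\cap\{t=0\}$ through this point. It has dimension $\dim\tX$. By
Lemma \ref{isotropic} we have $\dim W\le\dim\tX$, so $W_0$ is a component of $W$.

Localize $\gr\cM$ at the generic point of $W_0$. We obtain a module of dimension
one for which $t$ is a parameter. Therefore
\[
m({\rm coker}\,t)-m(\ker t)>0 ,
\]
where $t$ acts on $\gr\cM$. Multiplication by $t$ is injective on $\cM$. Applying
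Lemma \ref{euler} to the complex $t:\cM\to\cM$, we get $m(\gr J)>0$. Thus
$W_0\subset\Supp\gr J\subset W$.

By \eqref{rel}, the generator $j$ of the bimodule $J$ satisfies $\tA^{<0}j=0$. So
the ideal defining $B$ kills $j$ from the left, and the symbols of its elements
vanish on $\Supp\gr J$. In particular they vanish at $z$. This proves the first
assertion.

As a left module, $J$ is a sum of quotients of $\Delta$. So the annihilator
$\mathfrak a$ of $\Delta$ kills $J$, and $W_0\subset\var(\mathfrak a)\times\tX$. If
$\mathfrak a\ne0$, then $\var(\mathfrak a)$ is a union of leaves of dimension less
than $\dim\tX$. Lemma \ref{isotropic} then gives $\dim W_0<\dim\tX$, a
contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{exist}}
Let $S\subset X$ be an essential leaf. Put $\FF=\PP_S$ and $f=\dim\FF$. Let
$T'\subset T$ be the subtorus with Lie algebra $\ft'=\FF^\perp$. Let
$\cZ\subset\cX$ be the image of $\tX^{T'}$. By \eqref{perp} we have
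$\cZ\cap X=X_\FF$, and $\overline S$ is a component of this set by \S\ref{stab}.

\emph{Step 1. The fixed locus.} The set $\tX^{T'}$ is a finite union of smooth
symplectic varieties $Z$, namely the connected components of the fixed loci in the
leaves of $\tX$. For $\xi\in\ft'$, the function $\langle\mu,\xi\rangle$ is constant
on each $Z$. It is homogeneous of positive degree, so it vanishes there. Thus
$\cZ$ lies over $\FF$.

Over a point of $S$, the closed orbit has dimension $f$. This is the largest
possible dimension of an orbit in $\tX^{T'}$, so that orbit is the whole fiber of
$\tX^{T'}\to\cZ$. Choose $Z$ such that its part over $S$ dominates $S$. At the
points of this part, $T/T'$ has finite stabilizers, so $\mu:Z\to\FF$ is smooth
there. Since $Z\cap\mu^{-1}(0)$ has dimension at least $\dim S+f$ along this part,
we get $\dim Z\ge\dim S+2f$. The closure $\cZ_0$ of the image of $Z$ in $\cX$ is
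therefore irreducible, contains $S$, and satisfies
\begin{equation}\label{codim}
\dim\cZ_0\ge\dim S+f .
\end{equation}

\emph{Step 2. The parameter $\la_0$.} Choose homogeneous generators of $R$. Choose
a cocharacter $\gamma$ of $T'$ that is nontrivial on every generator on which $T'$
acts nontrivially. Then $\tX^\gamma=\tX^{T'}$.

The algebra $\tA$ is spanned by ordered monomials in lifts of the generators, with
those of negative $\gamma$-weight placed on the right. A monomial of
$\gamma$-weight zero and nonzero $T'$-weight ends in such a factor. So $T'$ acts
trivially on $B$, and $\ft'$ is central in $B$.

The leaves of $\Spec\gr B$ are the finitely many varieties $Z$ of Step 1. By (II),
$B$ has finitely many primes, all primitive. A central element is a scalar modulo
each of them, and their intersection is nilpotent. So every $\xi\in\ft'$ is
algebraic over $\C$ in $B$.

The invariant subalgebra $B^T$ is a quotient of $A_\PP$. By Proposition
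\ref{jacquet}, its associated variety is $\cZ$. A product of minimal primes of
$B^T$ vanishes, so $B^T$ has a prime quotient $Q$ whose associated variety contains
$\cZ_0$. In $Q$ the elements of $\ft'$ are scalars. Let $\la_0\in\PP$ be any
extension of the resulting linear function on $\ft'$.

\emph{Step 3. Specialization.} Let $\la\in\la_0+\FF$, and let $\xi_1,\dots,\xi_f$
span a complement to $\ft'$ in $\ft$. Let $C$ be the Koszul complex of the central
elements $\xi_i-\la(\xi_i)$ acting on $Q$. Then $H_0(C)$ is a quotient of $A_\la$.

The complex $\gr C$ is the Koszul complex of the functions
$\langle\mu,\xi_i\rangle$ on $\gr Q$. Its homology is supported on $X_\FF$. By
\eqref{codim}, these $f$ functions form a system of parameters for $\gr Q$ at the
generic point of $S$. The Euler characteristic of $\gr C$ at that point is thus a
Samuel multiplicity, and is positive.

By Lemma \ref{euler}, some $\gr H_j(C)$ has $S$ in its support. Each $H_j(C)$ is a
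finitely generated module over $H_0(C)$. Therefore
\[
\overline S\ \subset\ \Supp\gr H_0(C)\ \subset\ X_\FF .
\]
Some minimal prime of $H_0(C)$ then gives a prime ideal $I\subset A_\la$ with
$\overline S\subset\var(I)\subset X_\FF$. It is primitive by (II), and $\var(I)$ is
irreducible by (I). As $\overline S$ is a component of $X_\FF$, we conclude that
$\var(I)=\overline S$. \qed

\subsection{Proof of Corollary \ref{simple}}
If $X$ is not $\Q$-factorial and terminal, then $\pi$ contracts a curve. So
$\PP_S\ne\PP$ for some leaf $S$. A leaf that is maximal with this property is
essential and is not open. By Theorem \ref{exist}, it is the variety of a nonzero
proper ideal in some $A_\la$. \qed

\subsection{Proof of Theorem \ref{rfd}}
Take $T'=T$ and choose $\gamma$ as in Step 2. The assumption and Step 1 show that
$\tX^\gamma$ is a single point. Hence $B$ is finite dimensional, and so is each
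graded piece $\Delta^m$.

Let $\delta\in\ft$ be the derivative of $\gamma$, and let $\Sigma$ be its finite
set of eigenvalues on $B=\Delta^0$. The eigenvalues of $\delta$ on $\Delta$ lie in
$\Sigma+\Z_{\ge0}$, and its generalized eigenspaces are finite dimensional. Every
nonzero subquotient of $\Delta$ contains an eigenvector killed by $\tA^{<0}$. Such
a vector generates a $B$-module, so its eigenvalue lies in $\Sigma$. It follows
that $\Delta$ has finite length.

By Proposition \ref{jacquet}, the product of the annihilators of the composition
factors of $\Delta$ is zero. Since $\tA$ is a domain, some composition factor $M$
is faithful. Being simple, $M$ is the direct sum of its $\ft$-eigenspaces $M_\la$.
Each nonzero $M_\la$ is a finite dimensional simple $A_\la$-module. An element of
$A_\PP$ that kills all of them kills $M$, and is therefore zero. Applying this to
elements of $\C[\PP]$ gives the density statement. \qed

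\section{Applications and an example}
\subsection{Symplectic reflection algebras}
Let $\Gamma$ be a finite subgroup of $Sp(V)$. The spherical subalgebras
$eH_{1,c}e$ of the symplectic reflection algebras of $\Gamma$ are the quantizations
$A_\la$ of $V/\Gamma$, and $c\mapsto\la$ is an affine isomorphism \cite{Lo}. For
most groups, $V/\Gamma$ has no symplectic resolution and $H_{1,c}$ has no
triangular structure. Theorem \ref{goldie} applies nevertheless.

\begin{corollary}
For every $\Gamma$ and every $c$, each primitive ideal of $eH_{1,c}e$ lies in a
coherent family indexed by a full lattice of shifts of $c$. The nonunit members
of the family have the same associated variety and the same Goldie field. On a
translate of $\La^+$, their Goldie rank is a polynomial in the shift. In
particular, this holds for the dimensions of finite dimensional simple modules.
\end{corollary}

\subsection{A leaf that never occurs}
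Suppose that $Y$ is smooth. Theorem \ref{goldie}(iii) suggests that a leaf should
be an associated variety whenever the fibers of $\pi$ over it have the largest
possible dimension, half of its codimension. This is false, so the hypothesis of
Theorem \ref{exist} cannot be replaced by that condition.

Let $\g=\mathfrak{so}_9$, and let $\mathcal P$ be the variety of isotropic planes
in $\C^9$. Put $Y=T^*\mathcal P$ and $X=\Spec\C[Y]$, so that $\dim X=22$. The
moment map $X\to\g^*$ is finite. The minimal nilpotent orbit $\mathbb O$ has
dimension $12$.

\begin{proposition}
Some leaf of $X$ over $\mathbb O$ has fibers of dimension $5=\frac12(22-12)$. No
leaf over $\mathbb O$ is the associated variety of a primitive ideal in any
quantization of $X$.
\end{proposition}

\begin{proof}
An element $e\in\mathbb O\subset\Lambda^2\C^9$ determines an isotropic plane $\Pi$.
The cotangent space to $\mathcal P$ at a plane $U$ is $U\wedge U^\perp$. It
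contains $e$ if and only if $U\cap\Pi\ne0$ and $\Pi\subset U^\perp$. Such a plane
$U$ is given by a line $\ell\subset\Pi$ and an isotropic line in the
$6$-dimensional space $\Pi^\perp/\ell$. These planes form a variety of dimension
$1+4=5$.

The algebras $A_\la$ are the algebras of global twisted differential operators on
$\mathcal P$, and they are finite modules over $U\g$. A primitive ideal as in the
statement would therefore give a primitive ideal $\mathfrak J\subset U\g$ with
associated variety $\overline{\mathbb O}$. Its central character would have the
form
\[
(s+\tfrac12,\ s-\tfrac12,\ \tfrac32,\ \tfrac12),\qquad s\in\C .
\]
If $s\in\Z$, this character is integral. The variety of $\mathfrak J$ is then the
closure of a special orbit \cite{BV}. But $\mathbb O$ has Jordan type $(2^2,1^5)$
and is not special.

If $s\notin\Z$, the integral roots lie in a subsystem of type $B_2\times B_2$. So
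at least $16$ of the $32$ roots are not integral. The number of nonintegral roots
is a lower bound for $\dim\var(\mathfrak J)$ \cite{Jo}, and this contradicts
$\dim\mathbb O=12$.
\end{proof}

\end{document}
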